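# Interaction-induced delocalization of two particles in the Wegner orbital model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two particles with a Hubbard interaction in Wegner's model on $\mathbb Z^d$ with $W$ orbitals per site and hopping strength $W^{-b}$. For $b>1/2$ a single particle is exponentially localized at all energies, with a localization length that tends to zero as $W\to\infty$. We prove that for $1/2<b<1$, in every dimension, any nonzero interaction makes the two particles travel together over a distance that is a power of $W$. The exponent $1$ is sharp: for $b>1$ the two-particle Green function decays exponentially over such distances. In this sense the interaction squares the critical hopping strength, as Imry's scaling argument predicts.

## 1. Introduction

Rigorous results on finitely many interacting particles in a random medium mostly concern the stability of localization. Chulaevsky and Suhov [CS], Aizenman and Warzel [AW], and Fauser and Warzel [FW] showed that it persists if the disorder is strong, the interaction is weak, or the energy is close to the bottom of the spectrum. Their conditions and decay estimates deteriorate with each added particle. This raises the question whether a second particle can really undo localization.

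Dorokhov [Do], Shepelyansky [Sh] and Imry [Im] predicted that it can. The two-particle levels in a localization volume are much denser than the one-particle levels. If the interaction mixes them, a pair can move under a hopping far too weak to move either particle alone.

We prove this effect, with the sharp threshold, for an array of weakly coupled chaotic quantum dots. The interaction is the ordinary non-random Hubbard term, of either sign and any fixed strength.

Section 2 contains the main tool. It compares the interacting system with one in which the interaction is replaced by absorption, and shows that undoing this replacement can hardly decrease a certain conductance. Section 3 estimates that conductance in the absorbing system and proves the theorems. The appendices collect a priori estimates.

### 1.1. The model

Let $d\ge1$, and let $|\cdot|$ be the maximum norm. We work in an arbitrary finite set $\Omega\subset\mathbb Z^d$ containing $\{|x|\le W\}$. Its points are called *dots*. All estimates are uniform in $\Omega$.

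The one-particle Hamiltonian on $\ell^2(\Omega;\mathbb C^W)$ is Wegner's operator [We]
$$h=A+B,\qquad (h\psi)(x)=A_x\psi(x)+\sum_{y\sim x}B_{xy}\psi(y).$$
We assume:

- **(I)** The $A_x$ are GUE matrices whose entries have variance $1/W$.
- **(II)** For nearest neighbours, $B_{xy}=B_{yx}^*$ has independent centred complex Gaussian entries of variance $\lambda^2/W$, where $\lambda=W^{-b}$.
- **(III)** The matrices of different dots and bonds are independent.

Put $g=\lambda^2W$. For $b>1/2$ and large $W$, Peled, Schenker, Shamis and Sodin [PSSS, Theorem 1] proved localization at all energies. Their bound gives
$$\mathbb E\,\|1_x(h-E)^{-1}1_y\|^{1/2}\le CW^2\,(Cg^{1/4})^{|x-y|},\qquad E\in\mathbb R. \tag{1.1}$$
The one-particle localization length is thus $O(1/\log W)$.

Two bosons, or two electrons in a spin singlet, are described on the symmetric tensor square $\mathcal H$ of the one-particle space by
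$$H=H_0+U\Pi,\qquad H_0=h\otimes1+1\otimes h=H^A+H^B .$$
Here $\Pi$ projects onto the doubly occupied orbitals $\delta_{x,i}\otimes\delta_{x,i}$.

Let $S_{xy}$ project onto the states with the particles in the dots $x$ and $y$. Write $S_x=S_{xx}$ and $D=\operatorname{Tr}S_x=W(W+1)/2$. For a set $\mathcal A$ of unordered pairs of dots, let $S_{\mathcal A}$ be the sum of the corresponding $S_{xy}$. We start both particles in the dot $0$ and consider the time-averaged probability
$$p_t(\mathcal A)=\frac2t\int_0^\infty e^{-2s/t}\,\frac1D\operatorname{Tr}\big(S_{\mathcal A}\,e^{-isH}S_0\,e^{isH}\big)\,ds .$$

### 1.2. Main results

**Theorem 1.1.** *Let $1/2<b<1$. There are $\gamma,r,C>0$, depending only on $b$ and $d$, such that the following holds for every $U\ne0$ and $W\ge W_0(b,d,U)$.*

*(i) For every $t\ge W^2$ and every, possibly random, set $\mathcal A$ of at most $n$ pairs of dots,*
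$$\mathbb E\,p_t(\mathcal A)\le C\,n^{1/2}\,W^{-\gamma/2}.$$

*(ii) For $t=W^2$,*
$$\mathbb E\,p_t\big(\{\{x,y\}:\ |x-y|\le r,\ \ |x|,|y|\ge W^{\gamma/(2d)}\}\big)\ge1-CW^{-\gamma/4}.$$

The particles therefore move far and stay together. For $U=0$ and $t=W^2$, both remain within distance $r$ of the origin with probability at least $1-1/W$ (Lemma B.1). Letting $t\to\infty$ in (i) gives delocalization of eigenfunctions: any orthonormal eigenbasis satisfies $\mathbb E\,D^{-1}\sum_n\|S_0\Psi_n\|^4\le CW^{-\gamma/2}$. Theorem 1.1 also holds for $\Omega=\mathbb Z^d$.

The second theorem locates the threshold. Let $\chi_\ell$ project onto the states with a particle outside $\{|x|\le\ell\}$.

**Theorem 1.2.** *Let $U\neq0$, $b>1/2$ and $b\ne1$. Let $E$ be uniformly distributed in a compact interval $I_0\subset(-4,4)$, independently of $h$. There are $\mu,\gamma'>0$ such that, with $z=E+i\lambda^2W^{-\mu}$ and $\ell=W^{\gamma'}$, the following holds with probability tending to one as $W\to\infty$.*

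*(i) If $b<1$, then $\|\chi_\ell(H-z)^{-1}S_0\|\ge1$.*

*(ii) If $b>1$, then $\|\chi_\ell(H-z)^{-1}S_0\|\le e^{-\ell}$. Here any $\mu>0$ may be used.*

The threshold has a simple explanation. A particle leaves a dot at rate $\lambda^2$. The level spacing is $W^{-1}$ for one particle and $W^{-2}$ for two. The corresponding Thouless conductances are $\lambda^2W$ and $\lambda^2W^2$.

Theorem 1.2 also limits what the fractional moment method can give. Suppose that for some fixed $s\in(0,1)$ and $k$,
$$\mathbb E\|S_{xy}(H-z)^{-1}S_0\|^s\le W^ke^{-\max\{|x|,|y|\}/\xi}$$
whenever $\operatorname{Re}z\in I_0$ and $0<\operatorname{Im}z<1$. This is decay in the Hausdorff distance, as in [AW, FW]. For $1/2<b<1$, part (i) forces $\xi\ge cW^{\gamma'}/\log W$, in contrast with (1.1).

These are statements about polynomial distances, and $\gamma$ is small. We do not prove that the two-particle localization length is infinite for $d\ge3$, which Imry's argument also suggests. Nor do we treat the scalar Anderson chain.

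### 1.3. Comparison with existing results

The results of [CS, AW, FW] are upper bounds on transport. We know of no published proof that an interaction shifts the localization threshold of a random lattice model. In the physics literature the effect has been derived from a $\sigma$-model [FMP], and its size in the scalar chain has been debated [PS, KKF]. For a non-random Stark potential, interaction-induced dynamical delocalization was proved in [DHLV]. Delocalization theorems for band matrices, such as [YY, LY], concern one particle with a large conductance.

Section 2 builds on several known ideas. Resolvent martingales in which noise is traded for an imaginary part appear in [vSW]. The scheme of replacing artificial damping by true randomness, while following the graph Laplacian supplied by the Ward identity, is used in [OAI] for the scalar Anderson model. The network interpretation goes back to Büttiker [Bü]. We use no result of these papers.

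The present problem differs in that a dot has about $W^2$ two-particle states but only about $W^2$ random variables, and the interaction is not random. The fresh randomness comes from gauge invariance and consists of tensor squares of orthonormal vectors. It must be used down to energy scales close to the two-particle level spacing, without losing a conductance that is much smaller than the number of channels.

## 2. Replacing absorption by interaction

In Sections 2 and 3, except in the proof of Theorem 1.2(ii), we fix $1/2<b<1$ and $U\ne0$. Set
$$\mu=\tfrac1{100}\min\{2b-1,\,2-2b\},\quad \varepsilon=W^{-\mu},\quad \eta=\varepsilon\lambda^2,\quad L=\lfloor W^\gamma\rfloor,\quad \Lambda=\{|x|\le2L\}.$$
Then
$$g\le\varepsilon^{100},\qquad gW\ge\varepsilon^{-100},\qquad \eta\ge W^{-2}. \tag{2.1}$$

We write $X\prec Y$, $Y\succ X$ or $X=O_\prec(Y)$ if $|X|\le L^CY$ for large $W$, with $C$ depending only on $d$. In particular $|\Lambda|\prec1$ and $\log W\prec1$. The exponent $\gamma$ is chosen last, so that each of the finitely many factors $L^C$ is at most $\varepsilon^{-1/100}$.

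An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(W^{-k})$ for every $k$. The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert–Schmidt norms.

Let $\rho$ be the semicircle density on $[-2,2]$, and put
$$m(z)=\int\frac{(\rho*\rho)(e)}{e-z}\,de,\qquad \tau(z)=\frac U{1+Um(z)} .$$
The Fourier transform of $\rho$ is $O(|s|^{-3/2})$, so $m$ is bounded and Lipschitz in the upper half-plane. We take $z=E+i\eta$ with $E\in I=[-4+1/L,\,4-1/L]$. There $\operatorname{Im}m\ge cL^{-2}$, and hence
$$\operatorname{Im}\tau=-|\tau|^2\operatorname{Im}m,\qquad 1\prec|\operatorname{Im}\tau|\le|\tau|\prec1. \tag{2.2}$$

### 2.1. Setting and statement

The law of $h$ is invariant under a unitary change of basis in each dot, and such changes commute with all $S_{xy}$. We may therefore assume that
$$\Pi=\sum_{x,i}v_{xi}v_{xi}^*,\qquad v_{xi}=u_{xi}\otimes u_{xi},$$
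where the $(u_{xi})_{i\le W}$ are independent Haar-distributed orthonormal bases, independent of $h$. Let $\Pi_{\rm out}$ be the part of the sum with $x\notin\Lambda$. In this section $z$, $h$ and $\Pi_{\rm out}$ are fixed.

For a subspace $Q\subset\mathbb C^W$, let $u$ be uniform on its unit sphere and $v=u\otimes u$. For operators on $\operatorname{Sym}^2Q$ define
$$\langle X,Y\rangle_Q=\mathbb E\,\overline{\langle v,Xv\rangle}\langle v,Yv\rangle,\qquad \|X\|_Q^2=\langle X,X\rangle_Q .$$
We write $X^{(1)}$ for the partial trace of $X$ over one factor.

A *state* consists of a Hermitian operator $K$ and, for each $x\in\Lambda$, a subspace $Q_x$ of dimension $q_x$ in the dot $x$. Let $P_x$ project onto $\operatorname{Sym}^2Q_x$, and let $\sigma_x=P_x/\operatorname{Tr}P_x$. For $\zeta\in\mathbb R^\Lambda$ put
$$G^\zeta=\Big(K+\sum_{x\in\Lambda}(\tau q_x+\zeta_x)\sigma_x-z\Big)^{-1}.$$
The case of interest is $\zeta=0$. Other values serve to prove stability.

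The initial state is $K=H_0+U\Pi_{\rm out}$, $Q_x=\mathbb C^W$. A *step at $w$* draws a uniform unit vector $u\in Q_w$, adds $Uvv^*$ to $K$, and replaces $Q_w$ by $Q_w\ominus u$. Thus it reveals one vector of the Haar basis. We visit the dots of $\Lambda$ cyclically until all dimensions equal $q_0=\lceil\varepsilon^{-6}\rceil$. With $q=\max_xq_x$, we always have $q_x\in\{q-1,q\}$ and $q^{-1/2}\le\varepsilon^3$.

Put $\kappa_x=2|\operatorname{Im}\tau|/(q_x+1)$ and $\Gamma=\eta+\sum_x\kappa_xP_x$. For every $\zeta$, the Ward identity $\operatorname{Im}G=G\Gamma G^*=G^*\Gamma G$ gives $\|G\|\le1/\eta$ and
$$\|P_xGP_y\|\prec q,\qquad \|P_xGF\|_2^2+\|P_xG^*F\|_2^2\prec q\operatorname{Tr}F^*(\operatorname{Im}G)F \tag{2.3}$$
for any matrix $F$.

To define the conductance, let
$$V=\big(\sqrt\eta,\ (\sqrt{\kappa_x}P_x)_{x}\big):\ \mathcal H\to\mathcal H\oplus\bigoplus_{x\in\Lambda}\operatorname{Ran}P_x,\qquad \mathsf G=VG^0V^* .$$
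Since $V^*V=\Gamma$, we have $\operatorname{Im}\mathsf G=\mathsf G\mathsf G^*=\mathsf G^*\mathsf G$ and $\|\mathsf G\|\le1$. A real vector $f=(f_*,(f_x)_{x\in\Lambda})$ acts on the enlarged space as $f_*S_0\oplus\bigoplus_xf_x$. Define
$$\mathcal E(f)=\|[f,\mathsf G]\|_2^2,\qquad \mathcal C=\min\{\mathcal E(f):f_*=1\}.$$
This is the effective conductance of a resistor network. The two terminals are $\operatorname{Ran}S_0$ and its complement in $\mathcal H$, and there is one floating node for each dot of $\Lambda$.

Let $\mathcal Z$ consist of $0$ and the vectors $\sqrt\varepsilon\,2^j\,1_y$ with $y\in\Lambda$ and $1\le2^j\le W$.

**Theorem 2.1.** *Suppose that the initial state satisfies $\|P_x(G^\zeta-m)P_x\|_{Q_x}\le\varepsilon^{3/2}$ for all $x\in\Lambda$ and $\zeta\in\mathcal Z$. Let $\mathcal C_0$ be its conductance. Then, with probability $1-O_\prec(\varepsilon^{1/6})$ over the bases in $\Lambda$,*
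$$\eta^2\big\|[S_0,(H-z)^{-1}]\big\|_2^2\ \ge\ (1-2\varepsilon^{1/6})\,\mathcal C_0-O_\prec(\varepsilon^{-13}).$$

### 2.2. A single step

Call $G=G^\zeta$ *regular* if $\max_x|\zeta_x|\le q$ and the operators $X_x=P_x(G-m)P_x$ satisfy $\|X_x\|_{Q_x}\le\varepsilon$ for all $x$. By (2.3) and Lemma A.1(i), a regular $G$ satisfies
$$\|P_xGP_y\|_2^2\prec q^3,\qquad |\operatorname{Tr}X_x|+\|X_x^{(1)}\|_2+\|(P_x\operatorname{Im}G\,P_x)^{(1)}\|_2\le Cq^2\varepsilon. \tag{2.4}$$

In the next three lemmas $G$ is regular and we make one step at $w$. We drop the index $w$, mark the new state by a prime, and let $\mathbb E$ act on $u$ only. All quantities are bounded by fixed powers of $W$, so the exceptional events of w.o.p. estimates do not affect the expectations.

Put $R=P-P'$, a projection of rank $q$. The step adds $Uvv^*+Z$ to $G^{-1}$, where
$$Z=\Big(\tau+\frac{2\zeta_w}{q-1}\Big)\sigma-2\Big(\tau+\frac{\zeta_w}{q-1}\Big)\frac Rq .$$
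Since $\mathbb Evv^*=\sigma$ and $\mathbb ER=q\sigma$, the operator $Y=\tau vv^*+Z$ has mean zero. Define
$$T=\sigma+R/q,\qquad \Xi=(v^*,\,T^{1/2}):\mathcal H\to\mathbb C\oplus\mathcal H,$$
so that $\mathbb E\,\Xi^*\Xi=3\sigma$.

**Lemma 2.2.** *W.o.p. $G'=G-G\Theta G$, where, with errors in operator norm,*
$$\Theta=Y-YXY+\Xi^*O_\prec(\varepsilon^2)\,\Xi=Y+\Xi^*O_\prec(\varepsilon)\,\Xi=\Xi^*O_\prec(1)\,\Xi. \tag{2.5}$$
*Moreover, for all $x\in\Lambda$,*
$$\|\Xi G\Xi^*-\operatorname{diag}(m,0)\|_2\prec\varepsilon,\qquad \|P_xG\Xi^*\|_2+\|\Xi GP_x\|_2\prec\sqrt q. \tag{2.6}$$

*Proof.* Lemma A.1(ii),(iii) gives $\|\Xi X\Xi^*\|_2\prec\varepsilon$. Also $\|\Xi\Xi^*-\operatorname{diag}(1,0)\|_2\le Cq^{-1/2}$. Hence
$$\mathsf e:=\Xi G\Xi^*-\operatorname{diag}(m,0)=\Xi X\Xi^*+O(q^{-1/2})$$
obeys the first bound in (2.6). The second follows from (2.3) and Lemma A.1(iii), because $\operatorname{Tr}\Xi(\operatorname{Im}G)\Xi^*$ has bounded mean.

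Write $Uvv^*+Z=\Xi^*\operatorname{diag}(U,\mathsf d_1)\Xi$ with $\|\mathsf d_1\|\prec1$, and put $\mathsf d=\operatorname{diag}(\tau,\mathsf d_1)$. The resolvent identity and the definition of $\tau$ give $\Theta=\Xi^*\mathsf d(1+\mathsf e\mathsf d)^{-1}\Xi$. Expand in $\mathsf e$ and use $\Xi^*\mathsf d\,\Xi=Y$. ∎

### 2.3. Stability of the diagonal blocks

Let $\varrho=\max_{x,y}\,q\,\|P_xG\sigma_yGP_x\|_{Q_x}$.

**Lemma 2.3.** *For every $x\in\Lambda$,*
$$\mathbb E\|X_x'\|^2_{Q_x'}\le\|X_x\|^2_{Q_x}+O_\prec\big(\varepsilon^2(\varrho+\varepsilon)/q\big).$$

*Proof.* We use repeatedly that $\|F\|_{Q_x}\le Cq^{-2}\|F\|_1$. Let $\Delta=P_x(G'-G)P_x$. Lemma 2.2 gives $\|\Delta\|_1\prec q$ w.o.p. Since $\mathbb EY=0$, it also gives
$$\mathbb E\Delta=P_xG\,\mathbb E[YXY]\,GP_x+O_\prec(q\varepsilon^2)$$
in trace norm. By Lemma A.1(ii), $\mathbb E[YXY]$ is a combination, with coefficients $O_\prec(q^{-4})$, of the following three operators.

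- The operator $(\operatorname{Tr}X)P$ contributes $O_\prec(\varepsilon)P_xG\sigma GP_x$. This is $O_\prec(\varepsilon\varrho/q)$ in $\|\cdot\|_{Q_x}$.
- The operator $X$ contributes $O_\prec(q^{-4}\cdot q\cdot q^3)=O_\prec(1)$ in trace norm.
- For $P(X^{(1)}\otimes1)P$, factor $X^{(1)}=F_1F_2^*$ with $\|F_iF_i^*\|_2=\|X^{(1)}\|_2$. By (2.3) and (2.4),
$$\|P_xGP(F_1\otimes1)\|_2^2\prec q\operatorname{Tr}\big[F_1F_1^*\,(P\operatorname{Im}G\,P)^{(1)}\big]\prec q^5\varepsilon^2,$$
and likewise for $G^*$ and $F_2$. The contribution is $O_\prec(q\varepsilon^2)$ in trace norm.

Therefore
$$\|\mathbb E\Delta\|_{Q_x}\prec(\varepsilon\varrho+\varepsilon^2)/q. \tag{2.7}$$
For $x\ne w$ the lemma follows by expanding $\|X_x+\Delta\|^2_{Q_x}$.

Now let $x=w$, so that $X'=P'(X+\Delta)P'$. We claim that (2.7) also holds for
$$P'\Delta P'=\Delta-R\Delta-\Delta R+R\Delta R .$$
Since $R\le qT$, (2.6) gives $\|RG\Xi^*\|_2+\|\Xi GR\|_2\prec\sqrt q\,\varepsilon$. Hence, in trace norm, $R\Delta R=O_\prec(q\varepsilon^2)$ and
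$$\mathbb E[R\Delta]=-\mathbb E[RXY+mRY]\,GP+O_\prec(q\varepsilon^2).$$
By Lemma A.1(ii) and unitary invariance,
$$\mathbb E[RXY+mRY]=c_1\sigma+q^{-3}\big(c_2P(X^{(1)}\otimes1)P+c_3X\big),\qquad c_i\prec1 .$$
Here $\|\sigma GP\|_1\prec\sqrt q$ and $q^{-3}\|XGP\|_1\prec1$. For the remaining term, the vector $P(X^{(1)*}u\otimes u)$ lies in $\operatorname{Ran}R$. So w.o.p.
$$|\langle v,(X^{(1)}\otimes1)PGv\rangle|\le\|X^{(1)*}u\|\,\|RGv\|\prec q^{3/2}\varepsilon\cdot q^{1/2}\varepsilon .$$
It follows that $\|\mathbb E[R\Delta]\|_Q\prec\varepsilon^2/q$. The term $\Delta R$ is treated in the same way, which proves the claim.

Finally, $\mathbb E\|P'XP'\|_{Q'}^2=\|X\|_Q^2$, because a uniform vector in $Q'$ is uniform in $Q$ after averaging over $u$. Also $\|RX\|_1\le\sqrt q\|RX\|_2\prec q^{3/2}$ w.o.p., and similarly for $XR$. Thus $\|P'XP'-X\|_Q\prec q^{-1/2}$. On operators supported in $\operatorname{Sym}^2Q'$, (A.1) gives $\langle\cdot,\cdot\rangle_{Q'}=\frac{q+3}{q-1}\langle\cdot,\cdot\rangle_Q$. Consequently
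$$\mathbb E\|X'\|_{Q'}^2=\|X\|_Q^2+2\operatorname{Re}\langle X,\mathbb E[P'\Delta P']\rangle_Q+O_\prec(q^{-3/2}).$$
Since $q^{-3/2}\le\varepsilon^3/q$, this proves the lemma. ∎

### 2.4. The conductance is almost a submartingale

The errors in the next lemma are proportional to $\mathcal C$ itself. This allows us to follow a conductance much smaller than $q$.

**Lemma 2.4.** *Let $\zeta=0$. There is an event $\mathcal O$ of overwhelming probability such that*
$$|\mathcal C'-\mathcal C|\prec\mathcal C/q\ \text{ on }\mathcal O,\qquad \mathbb E[(\mathcal C'-\mathcal C)1_{\mathcal O}]\ge-O_\prec(\sqrt\varepsilon\,\mathcal C/q).$$

*Proof.* We now let $P,R,T,\Xi,\Theta$ act on the summand $\operatorname{Ran}P_w$ of the enlarged space, and regard $v$ as a vector there. Put $\theta=\Theta/\kappa$ and $\xi=\frac{q+1}qP'-P$. Then
$$\mathsf G'=(1+\xi)^{1/2}(\mathsf G-\mathsf G\theta\mathsf G)(1+\xi)^{1/2},\qquad \mathbb E\xi=-P/q,\qquad |\xi|\le CqT .$$
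Both $\theta$ and $\xi$ commute with $f$. Let
$$N=[f,\mathsf G],\qquad N_1=N\theta\mathsf G+\mathsf G\theta N,\qquad \hat N=N-N_1 .$$
Since $f$ is a scalar on $\operatorname{Ran}P$, we have $PNP=P\hat NP=0$. Therefore
$$\mathcal E'(f)=\|\hat N\|_2^2+\operatorname{Tr}\hat N^*\xi\hat N+\operatorname{Tr}\hat N\xi\hat N^*. \tag{2.8}$$

By Lemma A.1(iii), w.o.p. $\|\Xi F\|_2\prec\|N\|_2/q$ for $F=N,\ N^*,\ \mathsf GN^*,\ \mathsf G^*N$. This holds for all $f$ at once: apply it to an orthonormal basis of the space of all $N$, which has dimension at most $|\Lambda|+1$. Let $\mathcal O$ be the event on which these bounds and Lemma 2.2 hold. On $\mathcal O$, (2.6) and the Ward identity for $\mathsf G$ give
$$\|\Xi\mathsf G\|^2\prec1/q,\qquad \|T^{1/2}\mathsf G\|^2\prec\varepsilon/q,\qquad \|T^{1/2}\mathsf G\Xi^*\|\prec\varepsilon/q,$$
and the same bounds for $\mathsf G^*$.

Write $\mathcal E=\mathcal E(f)$, $\varphi=\kappa^{-1/2}\mathsf Gv$ and $\psi=\kappa^{-1/2}\mathsf G^*v$. Together with (2.5), these bounds give the following.

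1. $\operatorname{Tr}N^*N_1\prec\mathcal E/q$. Replacing $\Theta$ by the mean-zero operator $Y$ changes this trace by $O_\prec(\varepsilon\mathcal E/q)$.
2. $\|N_1\|_2^2\prec\mathcal E/q$ and $\|N_1-\tau[f,\varphi\psi^*]\|_2^2\prec\varepsilon\mathcal E/q$.
3. $\||\xi|^{1/2}N\|_2^2\prec\mathcal E/q$. Since $PN_1=P\mathsf G\theta N$, also $\||\xi|^{1/2}N_1\|_2^2\prec\varepsilon^2\mathcal E/q$. The same holds with $|\xi|^{1/2}$ on the right.

Hence on $\mathcal O$ we have $|\mathcal E'(f)-\mathcal E(f)|\le a\,\mathcal E(f)$ for all $f$, with $a\prec1/q$. Moreover,
$$\mathbb E[(\mathcal E'(f)-\mathcal E)1_{\mathcal O}]=|\tau|^2\,\mathbb E\|[f,\varphi\psi^*]\|_2^2-\frac{\|NP\|_2^2+\|PN\|_2^2}q+O_\prec\Big(\frac{\sqrt\varepsilon\,\mathcal E}q\Big). \tag{2.9}$$
The main terms are bounded by $W^C\mathcal E$, which allowed us to drop $1_{\mathcal O}$ from them.

Now let $f$ be a minimizer, so that $\mathcal E=\mathcal C$. Let $F_j$ be the projections onto the two terminals and the floating nodes. Let $f_j$ be the value of $f-f_w$ on $\operatorname{Ran}F_j$, and put
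$$\alpha_j=\mathbb E\|F_j\varphi\|^2=\frac{\|F_j\mathsf GP\|_2^2}{q|\operatorname{Im}\tau|},\qquad \beta_j=\mathbb E\|F_j\psi\|^2=\frac{\|P\mathsf GF_j\|_2^2}{q|\operatorname{Im}\tau|}.$$
Both families sum to $\operatorname{Tr}\sigma\operatorname{Im}G=\operatorname{Im}m+O(\varepsilon)$. Optimality of $f_w$ says that $\sum f_j\alpha_j=-\sum f_j\beta_j$. It follows that
$$\sum_{j,k}(f_j-f_k)^2\alpha_j\beta_k\ \ge\ \operatorname{Tr}(\sigma\operatorname{Im}G)\sum_jf_j^2(\alpha_j+\beta_j)=\operatorname{Tr}(\sigma\operatorname{Im}G)\,\frac{\|NP\|_2^2+\|PN\|_2^2}{q|\operatorname{Im}\tau|}.$$
By the correlation inequality in Lemma A.1(i),
$$\mathbb E\|[f,\varphi\psi^*]\|_2^2=\sum_{j,k}(f_j-f_k)^2\,\mathbb E\|F_j\varphi\|^2\|F_k\psi\|^2\ge\Big(1-\frac Cq\Big)\sum_{j,k}(f_j-f_k)^2\alpha_j\beta_k .$$
In view of (2.2), the right side of (2.9) is therefore at least $-O_\prec(\sqrt\varepsilon\,\mathcal C/q)$.

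It remains to minimize again. If $k_*=0$, then $k$ is $\mathcal E$-orthogonal to $f$. So on $\mathcal O$,
$$\mathcal E'(f+k)\ge\mathcal E'(f)+(1-a)\mathcal E(k)-2a\sqrt{\mathcal C\,\mathcal E(k)}\ge\mathcal E'(f)-2a^2\mathcal C .$$
Thus $\mathcal C'=\mathcal E'(f)+O_\prec(\mathcal C/q^2)$, which completes the proof. ∎

### 2.5. Proof of Theorem 2.1

We monitor $\zeta=0$ throughout, and $\zeta=\sqrt\varepsilon\,2^j1_y$ as long as $q\ge2^j$. We stop the process if a monitored $G^\zeta$ fails to be regular.

Before stopping, $\varrho\prec\sqrt\varepsilon$ for every monitored $\zeta$. To see this, take $\zeta=s1_y$ with $s=\sqrt\varepsilon\,2^j$ and $q/2<2^j\le q$. Then
$$G^0-G^\zeta=s\,G^0\sigma_yG^0-s^2\,G^0\sigma_yG^\zeta\sigma_yG^0 .$$
Compress by $P_x$. The left side has $\|\cdot\|_{Q_x}$-norm at most $2\varepsilon$. The last term has trace norm $O_\prec(s^2)$ by (2.3) and (2.4). So for $G^0$ we get $\varrho\prec\varepsilon q/s+s/q\prec\sqrt\varepsilon$.

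For any other monitored $\zeta$, the resolvent identity gives $\|P_x(G^\zeta-G^0)P_y\|_2\prec\sqrt\varepsilon\,q^{3/2}$. Hence its $\varrho$ differs from that of $G^0$ by $O_\prec(\sqrt\varepsilon)$.

The sum of $1/q$ over all steps is $O_\prec(1)$. By Lemma 2.3, the last monitored value of each $\|X_x\|_{Q_x}^2$ has expectation $O_\prec(\varepsilon^{5/2})$. By Markov's inequality and a union bound, the process is stopped with probability $O_\prec(\sqrt\varepsilon)$.

We may assume $\mathcal C_0>0$. Let $\Phi(\mathcal C)=(1-\mathcal C/\mathcal C_0)_+^2$. Each step increases $\mathbb E\Phi$ by at most $O_\prec(\sqrt\varepsilon/q)$. For $\mathcal C\le2\mathcal C_0$ this follows from Lemma 2.4 and Taylor's formula, and for $\mathcal C>2\mathcal C_0$ we have $\Phi(\mathcal C')=0$ on $\mathcal O$. So, with probability $1-O_\prec(\varepsilon^{1/6})$, the process reaches its end with $\mathcal C_{\rm end}\ge(1-\varepsilon^{1/6})\mathcal C_0$.

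Reveal the remaining basis vectors. The operators $G_{\rm end}$ and $(H-z)^{-1}$ have norm at most $1/\eta$, and their difference has rank at most $n=|\Lambda|q_0^2\prec\varepsilon^{-12}$. Taking all $f_x=0$ gives
$$\sqrt{\mathcal C_{\rm end}}\le\eta\|[S_0,G_{\rm end}]\|_2+\sqrt{2n}\le\eta\|[S_0,(H-z)^{-1}]\|_2+4\sqrt n .$$
Thus $\eta^2\|[S_0,(H-z)^{-1}]\|_2^2\ge(1-\varepsilon)\mathcal C_{\rm end}-16n/\varepsilon$. ∎

## 3. Proof of two-particle delocalization

We turn to the resolvent of the initial state,
$$M=\Big(H_0+U\Pi_{\rm out}+\sum_{x\in\Lambda}s_xS_x-z\Big)^{-1},\qquad s_x=\frac{\tau W+\zeta_x}D .$$
Here $|s_x|\prec1/W$ and $-\operatorname{Im}s_x=\kappa:=2|\operatorname{Im}\tau|/(W+1)\succ1/W$.

A *level* $a$ is an eigenvector $|a\rangle$ of one of the $A_x$, with eigenvalue $e_a$. Unordered pairs $\alpha=\{a,c\}$ label an orthonormal eigenbasis $|\alpha\rangle$ of $H^A$, with $e_\alpha=e_a+e_c$. We use the event $\mathcal G$ of Lemma A.2.

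### 3.1. A single dot

Let $M_x=(H^A+s_x-z)^{-1}S_x$.

**Lemma 3.1.** *For $x\in\Lambda$ and $\zeta\in\mathcal Z$,*
$$\int_I\mathbb E\|S_xMS_x-M_x\|_1\,dE\prec W^2\sqrt g,\qquad \int_I\mathbb E\|M_x-mS_x\|^2_{\mathbb C^W}\,dE\prec\frac1W .$$

*Proof.* For the first bound we may work on $\mathcal G$. The eigenvalues of $M_x$ are $O_\prec((|e_\alpha-E|+1/W)^{-1})$. By (A.2),
$$\|M_x\|\prec W,\qquad \|M_x\|_1\prec W^2,\qquad \|M_x\|_2^2\prec W^3 .$$

For a level $a$ of $x$, let $r_a=(A-e_a-i/W)^{-1}$ and
$$\psi_a=\sum_{k=0}^n(-r_aB)^k|a\rangle,\qquad n=\lceil4/(2b-1)\rceil .$$
Then
$$(h-e_a)\psi_a=\tfrac iW(\psi_a-|a\rangle)+B(-r_aB)^n|a\rangle .$$
By (A.2) with $\delta=1$, we have $\|(r_aB)^k|a\rangle\|\le(L^C\sqrt g)^k$. Hence $\|\psi_a-|a\rangle\|\prec\sqrt g$ and $\|(h-e_a)\psi_a\|\prec\sqrt g/W$.

Let $J$ be the tensor square of the map $|a\rangle\mapsto\psi_a$, restricted to $\operatorname{Ran}S_x$. Put $J_1=J-S_x$ and $J_2=H_0J-JH^A$. These operators depend neither on $E$ nor on the Haar bases, and
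$$\|J_1|\alpha\rangle\|\prec\sqrt g,\qquad \|J_2|\alpha\rangle\|\prec\sqrt g/W .$$
We have
$$S_xMS_x-M_x=S_xJ_1M_x-S_xMJ_1-S_xM\Big[J_2+\Big(\sum_ys_yS_y-s_x\Big)J_1+U\Pi_{\rm out}J_1\Big]M_x. \tag{3.1}$$
The first term has trace norm $O_\prec(W^2\sqrt g)$.

With $\tau=\tau(z)$, the function $M(z)$ is a matrix Herglotz function, and $-zM(z)\to1$ as $z\to i\infty$. So $M(z)=\int(e-z)^{-1}d\nu(e)$ for a positive matrix measure $\nu$ of total mass $1$. For fixed matrices $F,F'$, the Cauchy–Schwarz inequality bounds the trace-norm variation of $F^*\nu F'$ by $\|F\|_2\|F'\|_2$. Therefore
$$\int_I\|F^*MF'\|_1\,dE\prec\|F\|_2\|F'\|_2 .$$
We have $\|S_x\|_2\le W$, $\|J_1\|_2\prec W\sqrt g$ and $\|J_2\|_2\prec\sqrt g$. This bounds all remaining terms of (3.1) except the last.

In the last term, $\Pi_{\rm out}$ may be replaced by its part $\Pi'$ in $\{|y|\le3L\}$. By the Ward identity,
$$\int_I\|S_xM\Pi'\|_2^2\,dE\prec W\int\operatorname{Tr}\Pi'\operatorname{Im}M\,dE\prec W^2 .$$
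The average of $\Pi'$ over the Haar bases is at most $2/(W+1)$. So the average of $\|\Pi'J_1M_x\|_2^2$ is $O_\prec(gW^2)$. The Cauchy–Schwarz inequality completes the proof of the first bound.

For the second bound let $u$ be uniform in $\mathbb C^W$ and $\phi(s)=\langle u,e^{-isA_x}u\rangle$. Its mean $\phi_W$ is the Fourier transform of the mean GUE density $\rho_W$. Let $\phi_0$ be that of $\rho$. The function
$$F(w)=\langle v,(H^A-w)^{-1}v\rangle-m(w)=i\int_0^\infty e^{iws}\big(\phi(s)^2-\phi_0(s)^2\big)\,ds$$
is analytic in the upper half-plane.

Given $A_x$, the variance of $\phi(s)$ is at most $1/W$. Lemma A.1(iii) and the cumulant bound in Appendix A.2 then give $\mathbb E|\phi-\phi_W|^4\le CW^{-2}$. Thus
$$\mathbb E|\phi^2-\phi_0^2|^2\le C\big(W^{-2}+W^{-1}|\phi_W|^2+|\phi_W-\phi_0|^2\big).$$
By Plancherel's theorem, $\int\mathbb E|F(e+iy)|^2de\prec1/W$ whenever $y\succ1/W$.

The point $z-s_x$ lies within $O_\prec(1/W)$ of $E$ and has imaginary part $\succ1/W$. Bound $|F(z-s_x)|^2$ by its mean over the disc of radius $\kappa/2$ about that point, and integrate over $E$. The result is $O_\prec(1/W)$ in expectation. Finally, $|m(z-s_x)-m(z)|\prec1/W$. ∎

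### 3.2. The conductance of a bond

A pair passes from $x$ to a neighbour $y$ through the states with one particle in each dot. These states have width $\lambda^2$, so about $\lambda^2W^2=gW$ of them are resonant with a given energy. We show that most resonant states contribute $\succ1$ to the conductance.

**Lemma 3.2.** *Let $\zeta=0$ and $E\in I$, and let $x\sim y$ with $|x|,|y|\le L$. With probability at least $1-CL^{-3}$,*
$$\kappa^2\|S_yMS_x\|_2^2\succ gW .$$

*Proof.* **Step 1: counting.** Call $\beta=\{a,c\}$, with $a$ in $x$ and $c$ in $y$, *resonant* if $|e_\beta-E|\le\lambda^2$ and $|e_a-E/2|\le1/(8L)$. Then $|e_a|,|e_c|\le2-1/(4L)$. By Appendix A.2, the mean number of resonant pairs is at least $cgW/L^2$.

The variance of this number is at most $CgW$. Indeed, the conditional variance given $A_y$ has mean at most $CW(g+g^2)$. The conditional mean is a linear statistic of $A_y$ with a compactly supported test function bounded by $Cg$, so its variance is at most $CWg^2$.

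Put $\delta=g^{1/8}$. Call a resonant pair $\beta$ *isolated* if:

- **(R1)** $e_a$ and $e_c$ are at distance at least $L^{-d-5}/W$ from every other level in $\Lambda$.
- **(R2)** No pair $\beta'\ne\beta$ of levels from two different dots of $\Lambda$, with $|e_{\beta'}-E|\le\delta/W$, contains a level within $\delta^{-1/2}/W$ of $e_a$.

The $k$-point functions of the levels are at most $(CW)^k$. So the mean number of resonant pairs violating (R1) is at most $CgWL^{-5}$. A violation of (R2) but not (R1) involves four distinct levels, and the mean number of these is $O_\prec(gW\delta^{1/2})$. By the inequalities of Chebyshev and Markov, with probability $1-CL^{-3}$ there are at least $c'gW/L^2$ isolated pairs and $\mathcal G$ holds. The rest of the proof is deterministic.

Fix an isolated $\beta=\{a,c\}$. By (G3), choose levels $a'$ in $x$ and $c'$ in $y$ with
$$|e_{a'}-e_c|,\ |e_{c'}-e_a|\le L^2/W,\qquad |B_{a'c}|,\ |B_{c'a}|\ge\lambda/\sqrt W .$$
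Put $\alpha=\{a,a'\}$ and $\alpha'=\{c,c'\}$. We shall prove
$$|\langle\alpha'|M|\alpha\rangle|\succ W. \tag{3.2}$$
This implies the lemma, because $\beta\mapsto(\alpha,\alpha')$ is at most four-to-one and $\kappa\succ1/W$.

**Step 2: damping the other resonances.** Let $P_{\rm res}$ project onto the pairs $\beta'\neq\beta$ from two different dots of $\Lambda$ with $|e_{\beta'}-E|\le\delta/W$. By (R2), and since $|e_{\beta'}-e_\beta|\le2\delta/W$,

$(\ast)$ both levels of such a pair are at distance at least $\delta^{-1/2}/(2W)$ from $e_a$ and from $e_c$.

Work on the subspace with both particles in $\Lambda$. There let $M^\flat$ be the inverse of the compression of $M^{-1}-i(\delta/W)P_{\rm res}$. Let $G^\perp$ be the inverse of the further compression to $|\beta\rangle^\perp$. The Schur complement formula reads
$$M^\flat=G^\perp+\mathsf g\,\big(|\beta\rangle-G^\perp H^B|\beta\rangle\big)\big(\langle\beta|-\langle\beta|H^BG^\perp\big), \tag{3.3}$$
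where
$$\mathsf g^{-1}=e_\beta-z-\langle\beta|H^BG^\perp H^B|\beta\rangle,\qquad |\mathsf g|\le1/\eta .$$

Put $\omega=|H^A-E|+\delta/W$ and $\vartheta=\sqrt g/\delta=g^{3/8}$. Applying (A.2) with the level of the other particle fixed gives $\|\omega^{-1/2}H^B\omega^{-1/2}\|\prec\vartheta$. Let $G_0$ be $G^\perp$ without the hopping. It is diagonal, and $|G_0|\prec\omega^{-1}$. So the Born series $G^\perp=\sum_k(-G_0H^B)^kG_0$ converges. For $k\le 2$, its terms of order at least $k$ sum to $\omega^{-1/2}O_\prec(\vartheta^k)\,\omega^{-1/2}$. Note that $\omega\le2\delta/W$ on $|\beta\rangle$. We obtain four estimates.

(a) $\langle\alpha'|G^\perp|\alpha\rangle\prec\vartheta W/\delta=g^{1/4}W$.

(b) The moduli of $\langle\alpha'|G^\perp H^B|\beta\rangle$ and $\langle\beta|H^BG^\perp|\alpha\rangle$ are both $\succ\sqrt g$ and $\prec\sqrt g$. The leading terms have this size by the choice of $a'$ and $c'$. The remainders are $O_\prec(\vartheta^2)=O_\prec(g^{3/4})$.

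(c) $|\mathsf g|\succ\lambda^{-2}$. Indeed, (R1), (G1) and (A.2) give $\langle\beta|H^BG_0H^B|\beta\rangle\prec(\lambda^2/W)\cdot W$. The remainder is $O_\prec(\vartheta^3\delta/W)=O_\prec(\lambda^2g^{1/4})$.

(d) We have
$$\tfrac\delta W\|P_{\rm res}G^\perp|\alpha\rangle\|\prec g^{3/4},\qquad \tfrac\delta W\|P_{\rm res}G^\perp H^B|\beta\rangle\|\prec\lambda^2\delta^{1/4}.$$
The same bounds hold with $G^{\perp*}$ and $\alpha'$.

To prove (d), note that by $(\ast)$ no state in $\operatorname{Ran}P_{\rm res}$ is within one hop of $\alpha$, $\alpha'$ or $\beta$. This gives the first bound. For the second, paths with three or more hops contribute $O_\prec(\lambda^2g^{1/4})$. In a path with two hops from $\beta$ to $\operatorname{Ran}P_{\rm res}$, each particle hops once. Suppose the first hop takes $a$ to a level $k$. The intermediate energy denominator is then $\succ|e_k-e_a|$, which is at least $\delta^{-1/2}/(2W)$ by $(\ast)$. By (G2), $k$ belongs to $O_\prec(1)$ pairs in $\operatorname{Ran}P_{\rm res}$. The case in which $c$ hops first is the same. Hence
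$$\|P_{\rm res}H^BG_0H^B|\beta\rangle\|^2\prec\frac{\lambda^4}{W^2}\sum_{e\in\{e_a,e_c\}}\ \sum_{k:\,|e_k-e|\ge\delta^{-1/2}/(2W)}\frac1{|e_k-e|^2}\prec\lambda^4\delta^{1/2}.$$
This proves (d).

By (3.3) and (a)–(c), $|\langle\alpha'|M^\flat|\alpha\rangle|\succ g/\lambda^2=W$.

**Step 3: removing the damping.** Extend $M^\flat$ by zero, and define vectors $\mathsf r,\mathsf r'$ by
$$M^{-1}M^\flat|\alpha\rangle=|\alpha\rangle+\mathsf r,\qquad (M^*)^{-1}M^{\flat*}|\alpha'\rangle=|\alpha'\rangle+\mathsf r' .$$
Then $\mathsf r$ is the sum of $i(\delta/W)P_{\rm res}M^\flat|\alpha\rangle$ and a term from hops out of $\Lambda$. The latter needs at least $L-1$ orders of the Born series and is smaller than any power of $1/W$. By (3.3), (b) and (d),
$$\|\mathsf r\|,\ \|\mathsf r'\|\prec g^{3/4}+\eta^{-1}\sqrt g\,\lambda^2\delta^{1/4}\prec\varepsilon^{-1}g^{1/2+1/32}.$$
Finally,
$$\langle\alpha'|M|\alpha\rangle-\langle\alpha'|M^\flat|\alpha\rangle=-\langle\alpha'|M^\flat\mathsf r\rangle+\langle\mathsf r',M\mathsf r\rangle .$$
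By (2.1), the modulus of the right side is at most
$$(W/\delta+1/\eta)\,\|\mathsf r\|\,\|\mathsf r'\|\prec\varepsilon^{-3}g^{1/16}W\le\varepsilon^3W .$$
This proves (3.2). ∎

### 3.3. Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Let $x_j=(j,0,\dots,0)$ for $0\le j\le L$. Call $(E,h,\Pi_{\rm out})$ *good* if the conclusion of Lemma 3.2 holds for the $L$ bonds $x_{j-1}x_j$, and if
$$\|S_xMS_x-M_x\|_1\le\varepsilon^2W^2,\qquad \|M_x-mS_x\|_{\mathbb C^W}\le\varepsilon^2$$
for all $x\in\Lambda$ and $\zeta\in\mathcal Z$. By Lemmas 3.1 and 3.2, $\int_I\mathbb P(\text{not good})\,dE\le CL^{-2}$. Good triples satisfy the hypothesis of Theorem 2.1.

We bound $\mathcal C_0$ for a good triple. We have $(\kappa+\eta)\|M_x\|_2^2=\operatorname{Im}\operatorname{Tr}M_x$, and both $M_x$ and $S_xMS_x$ have norm $O_\prec(W)$. Hence
$$2\eta\kappa\|S_xMS_x\|_2^2\ge c_0:=2\eta D\operatorname{Im}m\cdot(1-1/L).$$
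The left side is the conductance between $\operatorname{Ran}S_x\subset\mathcal H$ and the floating node $x$. Since $c_0\le C\varepsilon gW$, each bond $x_{j-1}x_j$ has conductance at least $L^2c_0$. Discard all other resistors and write $f_j=f_{x_j}$. For $f_*=1$ this gives
$$\mathcal E(f)\ge c_0\Big[(1-f_0)^2+\sum_{j=1}^Lf_j^2+L^2\sum_{j=1}^L(f_j-f_{j-1})^2\Big]\ge c_0\Big[(1-f_0)^2+\frac L2f_0^2\Big]\ge c_0\Big(1-\frac2L\Big).$$

Write $G=(H-z)^{-1}$. Since $\eta D\ge\varepsilon^{-99}/2$, Theorem 2.1 shows that
$$\eta^2\|[S_0,G]\|_2^2\ge2\eta D\operatorname{Im}m\cdot(1-C/L) \tag{3.4}$$
outside a set of $dE\otimes\mathbb P$-measure $CL^{-2}$.

Let $p_t^0=p_t(\{\{0,0\}\})$ be the return probability. Plancherel's theorem gives
$$p_{1/\eta}(\mathcal A)=\frac\eta{\pi D}\int_{\mathbb R}\|S_{\mathcal A}GS_0\|_2^2\,dE,\qquad \int_{\mathbb R}\eta^2\|[S_0,G]\|_2^2\,dE=2\pi\eta D\,(1-p^0_{1/\eta}). \tag{3.5}$$
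Since $\int_I\operatorname{Im}m\,dE\ge\pi-C/L$, integrating (3.4) yields
$$\mathbb E\,p^0_{1/\eta}\le C/L. \tag{3.6}$$

Let $\bar S$ be the time average of $e^{-isH}S_0e^{isH}$ that appears in $p_t$. Let $\nu$ be the spectral measure of $S_0$ for the operator $[H,\cdot\,]$ on Hilbert–Schmidt operators. Then
$$\|\bar S\|_2^2=\int\frac{4\,d\nu(e)}{4+t^2e^2}=\operatorname{Tr}S_0\bar S=Dp_t^0 .$$
So $p_t^0$ is non-increasing in $t$. By the Cauchy–Schwarz inequality and $\operatorname{Tr}S_{\mathcal A}\le2nD$, we have $p_t(\mathcal A)\le(2np_t^0)^{1/2}$. Since $1/\eta\le W^2$, part (i) follows from (3.6).

For part (ii), apply (i) to the at most $CW^{\gamma/2}$ pairs with $|x-y|\le r$ and $\min\{|x|,|y|\}<W^{\gamma/(2d)}$. Lemma B.1 handles the pairs with $|x-y|>r$.

On $\mathbb Z^d$ the norms of the hopping blocks grow at most logarithmically, almost surely. So $H$ is essentially self-adjoint on finitely supported vectors and is the strong resolvent limit of its finite-volume restrictions. Thus (3.6) and Lemma B.1 pass to the limit, and with them the theorem. ∎

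*Proof of Theorem 1.2.* (i) Take $\gamma'=\gamma/(4d)$. On $I_0$ we have $\operatorname{Im}m\ge c$. Since $\|[S_0,G]\|_2^2\le2\|GS_0\|_2^2$, (3.4) gives $\eta\|GS_0\|_2^2\ge cD/2$ with probability tending to one.

There are at most $CW^{\gamma/2}$ pairs of dots in $\{|x|\le\ell\}$. By (3.5), (3.6) and the bound $p_t(\mathcal A)\le(2np^0_t)^{1/2}$, the quantity $\eta\|(1-\chi_\ell)GS_0\|_2^2/D$ tends to zero in probability. Hence $\|\chi_\ell GS_0\|^2\ge c/(4\eta)\ge1$ with probability tending to one.

(ii) Take $\gamma'=(b-1)/(4d)$. We may work in the full tensor square, of which $\mathcal H$ is an invariant subspace. Restrict both particles to $\{|x|\le\ell\}$, and let $\omega=|H^A+U\Pi-z|$. This operator is block diagonal, with blocks $\omega_{xy}$ indexed by ordered pairs of dots.

Consider the block of $\omega^{-1/2}H^B\omega^{-1/2}$ from $(x,y)$ to $(x',y)$. After taking the adjoint if necessary, $x'\ne y$. Then $A_{x'}$ enters only through $\omega_{x'y}$, which contains no interaction. By unitary invariance and $\rho_W\le C$, the average of $\omega_{x'y}^{-1}$ over $A_{x'}$ is at most $C\log W$. Next, $\mathbb EB_{x'x}^*B_{x'x}=\lambda^2$. Last, the average of $\operatorname{Tr}\omega_{xy}^{-1}$ over $E$ is at most $CW^2\log W$. Hops of the second particle are treated in the same way. Therefore
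$$\mathbb E\|\omega^{-1/2}H^B\omega^{-1/2}\|_2^2\le C\ell^{2d}\lambda^2W^2\log^2W .$$

With probability tending to one, this norm is thus at most $W^{-(b-1)/2}$. The Born series for the restricted resolvent then converges, and reaching the boundary from $(0,0)$ takes at least $\lfloor\ell\rfloor$ hops. The hopping across the boundary has norm at most $1$ w.o.p. The resolvent identity gives
$$\|\chi_\ell(H-z)^{-1}S_0\|\le2(\operatorname{Im}z)^{-2}\,W^{-(b-1)\lfloor\ell\rfloor/2}\le e^{-\ell}. \qquad∎$$

## Appendix A. A priori estimates

### A.1. Averages over the sphere

Let $\dim Q=q\ge2$, and let $u,v,P,\sigma,R$ be as in Section 2. Let $X,Y$ be operators on $\operatorname{Sym}^2Q$, and put $\tilde X=P(X^{(1)}\otimes1)P$.

**Lemma A.1.** *(i) We have*
$$\langle X,Y\rangle_Q=\frac{4\,\overline{\operatorname{Tr}X}\operatorname{Tr}Y+16\operatorname{Tr}X^{(1)*}Y^{(1)}+4\operatorname{Tr}X^*Y}{q(q+1)(q+2)(q+3)}. \tag{A.1}$$
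*In particular, $q^2\|X\|_Q$ is comparable to $|\operatorname{Tr}X|+\|X^{(1)}\|_2+\|X\|_2$, which is at most $3\|X\|_1$. If $X,Y\ge0$, then $\langle X,Y\rangle_Q\ge(1-C/q)\operatorname{Tr}(\sigma X)\operatorname{Tr}(\sigma Y)$.*

*(ii) For $F,F'\in\{vv^*,\sigma,R/q\}$,*
$$\mathbb E[FXF']=q^{-4}\big(c_1(\operatorname{Tr}X)P+c_2\tilde X+c_3X\big),\qquad |c_i|\le C,$$
*and $|c_1|\le C/q$ unless $F=F'=vv^*$. In particular, $\mathbb E\|F^{1/2}XF'^{1/2}\|_2^2\le C\|X\|_Q^2$.*

*(iii) A nonnegative polynomial $F$ of bounded degree in $u,\bar u$ satisfies $\mathbb EF^k\le C_k(\mathbb EF)^k$, uniformly in $q$. Hence $F\le L\,\mathbb EF$ w.o.p.*

*Proof.* The average of $(uu^*)^{\otimes k}$ is the sum of all permutation operators, divided by $q(q+1)\cdots(q+k-1)$. Put $\hat R=2P(uu^*\otimes1)P=R+vv^*$. Counting permutations gives
$$\mathbb E[vv^*Xvv^*]=\frac{4(\operatorname{Tr}X)P+16\tilde X+4X}{q(q+1)(q+2)(q+3)},$$
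$$\mathbb E[vv^*X\hat R]=\mathbb E[\hat RXvv^*]=\frac{8\tilde X+4X}{q(q+1)(q+2)},\qquad \mathbb E[\hat RX\hat R]=\frac{4\tilde X+4X}{q(q+1)} .$$
These imply (i) and (ii). Part (iii) is the equivalence of moments of polynomials, which follows from hypercontractivity on the sphere [MW]. ∎

### A.2. The levels

The eigenvalues of $A_x$ form a determinantal process whose kernel is an orthogonal projection of rank $W$ [AGZ]. Its intensity $W\rho_W$ satisfies $\rho_W\le C$ [PSSS, Theorem 2]. By [GT],
$$|\rho_W(e)-\rho(e)|\le\frac C{W(4-e^2)}\qquad\text{for }|e|\le2-CW^{-2/3}.$$
Hence $\int|\rho_W-\rho|^2\le C\int|\rho_W-\rho|\prec1/W$. We use the following standard consequences of the determinantal structure [AGZ, So].

- The $k$-point functions are at most $(CW)^k$.
- $\operatorname{Var}\sum_af(e_a)\le W\int|f|^2\rho_W$.
- If $|f|\le1$, the $k$-th cumulant of $\sum_af(e_a)$ is at most $C_kW$ in modulus.
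- The number of eigenvalues in an interval is distributed as a sum of independent Bernoulli variables.

**Lemma A.2.** *There is an event $\mathcal G$ of overwhelming probability, depending only on $h$, on which the following holds in $\{|x|\le3L\}$.*

- **(G1)** *The matrix elements $B_{ac}=\langle a|B|c\rangle$ satisfy $|B_{ac}|\le L\lambda/\sqrt W$.*
- **(G2)** *Every interval of length $1/W$ contains at most $L$ levels of each dot.*
- **(G3)** *If $|e_a|\le2-1/(4L)$, each neighbouring dot has a level $c$ with $|e_c-e_a|\le L^2/W$ and $|B_{ac}|\ge\lambda/\sqrt W$.*

*On $\mathcal G$, for all $e\in\mathbb R$ and $0<\delta\le1$, the restrictions of $\omega=|A-e|+\delta/W$ and $B$ to this cube satisfy*
$$\operatorname{Tr}\omega^{-1}\prec W/\delta,\qquad \|\omega^{-1/2}B\,\omega^{-1/2}\|\prec\sqrt g/\delta. \tag{A.2}$$

*Proof.* Given $A$, the $B_{ac}$ are again independent Gaussians, up to Hermitian symmetry. The interval in (G3) contains on average at least $cL^{3/2}$ levels. So (G1)–(G3) follow from Gaussian and Chernoff bounds. Property (G2) gives the first bound in (A.2). By (G1), the Hilbert–Schmidt norm of $\omega^{-1/2}B\omega^{-1/2}$ is at most $L\lambda W^{-1/2}\operatorname{Tr}\omega^{-1}$, which gives the second. ∎

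## Appendix B. The particles stay together

**Lemma B.1.** *Let $b>1/2$ and $t=W^2$. There is $r=r(b,d)$ such that $\mathbb E\,p_t(\{|x-y|>r\})\le1/W$ for every fixed $U$ and large $W$. If $U=0$, then also $\mathbb E\,p_t(\{\max\{|x|,|y|\}>r\})\le1/W$.*

*Proof.* By subharmonicity, (1.1) extends to complex energies. For $x\ne y$ and $z=E\pm iW^{-3}$ we also have
$$\|1_x(h-z)^{-1}1_y\|\le\frac{CW^3(1+\|h1_x\|)(1+\|h1_y\|)}{1+E^2}.$$
Combine the two bounds by Hölder's inequality, and write the propagator as a Fourier integral of the resolvent. This gives
$$\mathbb E\sup_{|s|\le W^3}\|1_xe^{-ish}1_y\|\le W^{C-c|x-y|}$$
with $c=c(b)>0$. Times $s>W^3$ have weight $e^{-2W}$ in $p_t$. This proves the claim for $U=0$.

Let $\chi$ project onto separations larger than $r$, and put $k_x=\sup_{|s|\le W^3}\|\chi e^{-isH_0}S_x\|$. The last estimate gives $\mathbb Ek_x^2\le W^{C-cr/2}$. Since $\Pi=\sum_xS_x\Pi S_x$, Duhamel's formula yields, for $s\le W^3$,
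$$\|\chi e^{-isH}S_0\|\le(1+|U|W^3)\sum_xk_xn_x,\qquad n_x=\sup_{0\le s\le W^3}\|S_xe^{-isH}S_0\|\le1 .$$
Expand $e^{-isH}$ in a Dyson series in $H^B$. The norms of the hopping blocks are sub-Gaussian, so
$$(\mathbb En_x^2)^{1/2}\le\sum_{j\ge|x|}(CW^3/\sqrt j)^j\qquad(x\neq0).$$
Hence $\sum_x(\mathbb En_x^2)^{1/2}\le CW^{6d}$. The Cauchy–Schwarz inequality proves the claim once $r$ is large enough. ∎
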